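\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\F{\mathcal F}
\DeclareMathOperator\aut{Aut}
\DeclareMathOperator\inn{Inn}
\DeclareMathOperator\out{Out}
\DeclareMathOperator\ad{ad}

\begin{document}

\begin{abstract}
Let $\mathcal T_n$ be the kernel of $\aut(F_n)\to\aut(\Z^n)$, $n\ge3$. We prove that, in every word metric on $\mathcal T_n$, the elements which are non-iwip or non-hyperbolic form an exponentially small proportion of the balls, and we determine all the finitely generated subgroups of $\aut(F_n)$ with this property. The proof shows that every word metric on an acylindrically hyperbolic group has purely exponential growth, and that uniform random walk estimates, including the large sieve, transfer to its balls.
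\end{abstract}

\title{Exponentially small sets in word metrics: $\aut(F_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $G$ be a group with a finite symmetric generating set $\Sigma$. There are two standard ways to measure a subset $Z\subseteq G$. The first uses the product $w_k$ of $k$ independent uniform elements of $\Sigma$. Here $\Sigma$ is taken to be \emph{admissible}, i.e.\ its Cayley graph is not bipartite. We call $Z$ \emph{exponentially small for the walk} if $\mathbb P(w_k\in Z)\le ce^{-\alpha k}$ for some $c,\alpha>0$ and all $k$. The second uses the ball $B_k$ of radius $k$ in the Cayley graph. We call $Z$ \emph{exponentially small in balls} if, for some $c,\alpha>0$,
$$|Z\cap B_k|\le ce^{-\alpha k}|B_k|\qquad\text{for all }k.$$
An estimate of the first kind gives no direct information about the second, since the walk may be concentrated on an exponentially small part of the ball.

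We are interested in the set of automorphisms of the free group $F_n$, $n\ge3$, which are non-iwip or non-hyperbolic (the definitions are in Section \ref{sec iwip}). Kapovich and Rivin \cite{Ri} showed that it is exponentially small for walks on $\aut(F_n)$. Lubotzky and Meiri \cite{LM3} proved the same for $\mathcal T_n:=\ker(\aut(F_n)\to\aut(\Z^n))$. Both proofs use the large sieve. Actions on hyperbolic spaces have since given such results for walks on general non-elementary subgroups, see \cite{MT,Go,Ch2}.

Balls have proved harder. Gekhtman, Taylor and Tiozzo \cite{GTT} treated actions of hyperbolic groups. Choi \cite{Ch1} proved that iwip elements have density one in the balls of $\out(F_n)$. The closest result to ours is due to Ding and Yang \cite{DY1}. They obtained an exponential rate for actions with WPD elements, and hence for non-elementary subgroups of $\out(F_n)$. This does not reach $\mathcal T_n$ or $\aut(F_n)$. The inner automorphisms act trivially on the graphs which detect iwip elements, so these actions have no WPD elements. Moreover, the preimage under a quotient map of a set which is small in balls need not be small, as $F_2\times F_3\to F_2$ shows \cite[Example 1]{GTT}.

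In this paper we prove that in $\mathcal T_n$ the non-iwip and the non-hyperbolic elements are exponentially small in the balls of \emph{every} finite generating set. In fact we settle the question for all finitely generated $\Gamma\le\aut(F_n)$. The following three statements are equivalent: these elements are exponentially small in the balls of $\Gamma$; they are exponentially small for the walks on $\Gamma$; and $\Gamma$ contains a hyperbolic iwip element and has a non-virtually-cyclic image in $\out(F_n)$. We make no attempt to optimize $\alpha$.

The proof rests on two results about an arbitrary word metric on an acylindrically hyperbolic group. The first (Theorem \ref{growth}) is that the growth is purely exponential:
$$e^{\omega k}\le|B_k|\le Ce^{\omega k}.$$
This was asked for mapping class groups and $\out(F_n)$ in \cite[Question 1.7]{Ch1}, and is listed as open in \cite{DY1}; see \cite{DY2} for earlier upper bounds.\footnote{Ding and Yang \cite{DY1} show that purely exponential growth implies that the conjugacy growth series is transcendental. Together with their work, Theorem \ref{growth} therefore proves the conjecture of Antol\'in and Ciobanu to this effect.} The second (Theorem \ref{transfer}) is that a random walk estimate which is unaffected by inserting arbitrary fixed elements between the steps also holds in balls. This applies to the non-loxodromic elements of \emph{any} non-elementary action on a hyperbolic space, with no WPD assumption on that action. It also applies to non-co-amenable subgroups and to the sets handled by the large sieve.

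The growth estimate is proved in Section 2 and the transfer theorem in Section 3. Section 4 supplies the sets to which the latter applies. In Section 5 we put a criterion of Genevois and Horbez in the form we need. Section 6 deals with iwip and hyperbolic elements and ends with the main result, Theorem \ref{main}.

\section{Growth of balls}

Let $G$ act by isometries on a geodesic space $X$ which is $\delta$-hyperbolic, in the sense that Gromov products satisfy
\begin{equation}\label{hyp}
(x\cdot z)_w\ge\min\{(x\cdot y)_w,(y\cdot z)_w\}-\delta .
\end{equation}
Fix $o\in X$ and write $\langle g,h\rangle:=(go\cdot ho)_o$. Assume that the action is \emph{non-elementary}, i.e.\ there are two independent loxodromic elements. Then for every $q$ there are $q$ pairwise independent ones. Taking high powers of them and using \eqref{hyp}, we get a constant $\kappa$ and, for every $R$, a set $\F\subseteq G$ of size $q$ such that $d(o,fo)\ge R$ for all $f\in\F$ and:
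\begin{itemize}
\item[(S)] For every $g\in G$, at most one $f\in\F$ has $\langle g,f\rangle>\kappa$, and at most one has $\langle g,f^{-1}\rangle>\kappa$.
\end{itemize}
We always take $R\ge3\kappa+5\delta+1$, and we put $E:=3\kappa+6\delta$.

A word $g_0f_1g_1\cdots f_mg_m$ with $g_i\in G$ and $f_i\in\F$ is called \emph{reduced} if
$$\langle f_i^{-1},g_i\rangle\le\kappa\quad\text{and}\quad\langle(f_{i-1}g_{i-1})^{-1},f_i\rangle\le\kappa\qquad(1\le i\le m),$$
where $f_0:=1$. If $q\ge3$, then by (S) any $g_0,\dots,g_m$ can be completed to a reduced word, choosing $f_1,f_2,\dots$ in turn. We say that $u\in G$ is an \emph{$f$-marker} of $g$ if
$$d(o,uo)+d(uo,ufo)+d(ufo,go)\le d(o,go)+2E .$$
In this case $(o\cdot go)_{uo}\le E$ and $(o\cdot go)_{ufo}\le E$.

\begin{lemma}\label{reduced}
Let $g=g_0f_1g_1\cdots f_mg_m$ be reduced. Put $u_i:=g_0f_1\cdots g_{i-1}$, so that $u_{m+1}=g$. Then for $1\le i\le m$ the element $u_i$ is an $f_i$-marker of $g$, and $(o\cdot u_{i+1}o)_{u_io}\le E$. Moreover, $d(o,go)\ge m$.
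\end{lemma}
\begin{proof}
Put $p_0=o$, $p_i=u_io$ and $p_i'=u_if_io$. The assumptions say that $(p_i\cdot p_{i+1})_{p_i'}\le\kappa$ and $(p_{i-1}\cdot p_i')_{p_i}\le\kappa$. The first gives
$$d(p_i,p_{i+1})\ge(p_i'\cdot p_{i+1})_{p_i}\ge R-\kappa\ge2\kappa+5\delta+1 .$$
The second and \eqref{hyp} then give $(p_{i-1}\cdot p_{i+1})_{p_i}\le\kappa+\delta$.

By induction on $i$ we get $(p_j\cdot p_{i+1})_{p_i}\le\kappa+2\delta$ for $j<i$. Indeed, for $j<i-1$ the case $i-1$ gives $(p_j\cdot p_{i-1})_{p_i}>\kappa+3\delta$, and \eqref{hyp} applies. Symmetrically, $(p_{i+1}\cdot p_l)_{p_i}>\kappa+3\delta$ for $l>i$. Hence $(p_j\cdot p_l)_{p_i}\le\kappa+3\delta$ whenever $j<i<l$.

It follows that $d(o,p_{i+1})\ge d(o,p_i)+1$ for $1\le i\le m$, and that
\begin{align*}
d(o,p_i)+d(p_i,p_i')+d(p_i',go)&\le d(o,p_i)+d(p_i,p_{i+1})+d(p_{i+1},go)+2\kappa\\
&\le d(o,go)+2E.\qedhere
\end{align*}
\end{proof}

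Now let $G$ be a finitely generated \emph{acylindrically hyperbolic} group \cite{Os}. This means that the non-elementary action can be chosen so that for every $\varepsilon$ there are $R_\varepsilon,M_\varepsilon$ with the following property: for any two points at distance at least $R_\varepsilon$, at most $M_\varepsilon$ elements of $G$ move both by at most $\varepsilon$. Fix such an action, and fix $\F$ with $q=3$ and $R\ge R_\varepsilon$ for $\varepsilon=4E+2\delta+1$. Let $M:=M_\varepsilon$.

Fix a finite symmetric generating set $\Sigma$, with word length $|\cdot|$ and spheres $S_k$. Put
$$\omega:=\lim_k\tfrac1k\log|S_k|,\qquad K:=\max_{s\in\Sigma}d(o,so),\qquad L:=\max_{f\in\F}|f| .$$
We have $\omega>0$, and $|S_k|\ge e^{\omega k}$ by submultiplicativity.

\begin{lemma}\label{markers}
Let $g\in G$, $f\in\F$, and let $J$ be an interval of length $t$. Then $g$ has at most $M(t+1)$ $f$-markers $u$ with $d(o,uo)\in J$.
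\end{lemma}
\begin{proof}
If $(o\cdot go)_p\le E$ and $(o\cdot go)_{p'}\le E$, then \eqref{hyp} gives $(p\cdot p')_o\ge\min\{d(o,p),d(o,p')\}-E-\delta$. That is,
$$d(p,p')\le|d(o,p)-d(o,p')|+2E+2\delta .$$
Let $u,v$ be $f$-markers with $|d(o,uo)-d(o,vo)|\le1$. Then $|d(o,ufo)-d(o,vfo)|\le2E+1$. So $u^{-1}v$ moves both $o$ and $fo$ by at most $4E+2\delta+1$, and there are at most $M$ such elements.
\end{proof}

The next proof joins elements by bounded connecting words, as in \cite{Ya,DY2}. The point is to sum over an annulus of $X$, without restricting the word length.

\begin{prop}\label{kraft}
There is $C_0$ such that for every $r\ge0$,
$$\sum_{g:\ d(o,go)\le r}e^{-\omega|g|}\le C_0(r+1).$$
\end{prop}
\begin{proof}
It is enough to bound the sum over $A:=\{g: r\le d(o,go)<r+1\}$ independently of $r$. Complete each $(g_0,\dots,g_m)\in A^{m+1}$ to a reduced word, with product $g$. Then $|g|\le\sum|g_i|+mL$.

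Suppose that $g$ and $f_1,\dots,f_m$ are given. By Lemma \ref{reduced}, $d(o,u_{i+1}o)-d(o,u_io)$ differs from $r$ by at most a constant independent of $r$, and so does $d(o,u_1o)$. By Lemma \ref{markers} there are at most $M'$ choices for each of $u_1,\dots,u_m$ in turn, with $M'$ independent of $r$. These choices determine the $g_i$. Thus for $s>\omega$,
$$\Big(\sum_{g\in A}e^{-s|g|}\Big)^{m+1}\le(3M'e^{sL})^m\sum_{g\in G}e^{-s|g|}<\infty .$$
Take $m$-th roots, let $m\to\infty$, and then let $s\to\omega$.
\end{proof}

\begin{thm}\label{growth}
For every finite symmetric generating set of an acylindrically hyperbolic group there is $C$ such that $e^{\omega k}\le|S_k|\le|B_k|\le Ce^{\omega k}$ for all $k$.
\end{thm}
\begin{proof}
Put $a_k=|S_k|e^{-\omega k}$. Since $d(o,go)\le K|g|$, Proposition \ref{kraft} gives $\sum_{j\le k}a_j\le C_0(Kk+1)$. For $0\le j\le k$ we have
$$\sqrt{a_k}\le\sqrt{a_ja_{k-j}}\le(a_j+a_{k-j})/2 .$$
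Averaging over $j$ gives $\sqrt{a_k}\le C_0(K+1)$.\footnote{This way of passing from averages to individual terms is used for self-avoiding walks in \cite{Hu}.} The bound for balls follows since $\omega>0$.
\end{proof}

\section{From random walks to balls}

We identify an element of $G$ with its Dirac measure, and write $\|\mu\|$ for the mass of a measure $\mu$. A function $\chi:G\to[0,1]$ is called \emph{uniformly small} if there are a finitely supported probability measure $\nu$ on $G$ and constants $c>0$, $0<\lambda<1$ such that
\begin{equation}\label{unif}
\int\chi\,d(g_0*\nu*g_1*\cdots*\nu*g_m)\le c\lambda^m
\end{equation}
for all $m\ge0$ and all $g_0,\dots,g_m\in G$. A set is uniformly small if its indicator function is. The goal of this section is to show that such a function has exponentially small averages on balls.

We keep the acylindrical action and the notation of Section 2. For $g\in G$ and $x\in X$ put $\psi_g(x):=(x\cdot go)_o$, and write $\psi_g(u):=\psi_g(uo)$ for $u\in G$. This function takes values in $[0,d(o,go)]$. It is $1$-Lipschitz on $X$ and $K$-Lipschitz on $G$. Let $z_r$ be the point at distance $r$ from $o$ on a fixed geodesic $[o,go]$. By approximation by trees, there is $\delta'$, depending only on $\delta$, such that:
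\begin{itemize}
\item[(T)] If $\psi_g(x)+\delta'\le r\le\psi_g(y)-\delta'$, then every geodesic $[x,y]$ passes within $\delta'$ of $z_r$.
\end{itemize}
A path in the Cayley graph \emph{crosses} $[r,r']$ if $\psi_g\le r$ at one endpoint and $\psi_g\ge r'$ at the other. Variants of the next lemma appear in \cite{Si,Ch1,DY1}.

\begin{lemma}\label{meet}
For every $\Lambda$ there are $t_0,D$ with the following property, for all $g\in G$. If two paths of length at most $\Lambda t$ cross the same interval of length $t\ge t_0$, then they have vertices at word distance at most $D$.
\end{lemma}
\begin{proof}
Let $R'=R_{4\delta'+4}$ and $t_0=R'+K+4\delta'+2$. Let the interval be $[r,r+t]$, and put $r_j=r+jt_0$ for $0\le j\le\lfloor t/t_0\rfloor$. Orient both paths to start where $\psi_g\le r$. On each of them mark, for every $j$, the first vertex with $\psi_g\ge r_j$. At this vertex $\psi_g\le r_j+K$.

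On each path, at most a third of the subpaths between consecutive marks are longer than $6\Lambda t_0$. So for some $j$ the $j$-th subpaths go from $v$ to $va$ and from $w$ to $wb$, with $|a|,|b|\le6\Lambda t_0$. By (T), both $v[o,ao]$ and $w[o,bo]$ pass within $\delta'$ of each of the points $z_{r_j+K+\delta'}$ and $z_{r_{j+1}-\delta'}$.

Fix a finite set $Q$ which is $1$-dense in a union of geodesics $[o,ao]$, one for each $a$ with $|a|\le6\Lambda t_0$. Then $v^{-1}w$ takes two points of $Q$, at distance at least $R'$ from each other, to within $2\delta'+2$ of two points of $Q$. By acylindricity only finitely many elements do this. Let $D$ bound their lengths.
\end{proof}

Call $b\in G$ \emph{$\Lambda$-quick} if there is a geodesic $1=b_0,b_1,\dots,b_{|b|}=b$ in the Cayley graph such that for every $1\le t\le d(o,bo)$ some $j\le\Lambda t$ has $\langle b_j,b\rangle\ge t$. A \emph{$\Lambda$-quick cut} of $g$ is a pair $(a,b)$ such that $g=ab$, $|g|=|a|+|b|$, and both $a^{-1}$ and $b$ are $\Lambda$-quick.

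\begin{lemma}\label{cuts}
For every $c>0$ there are $\Lambda,c'>0$ such that, for all large $N$, every $g\in B_N$ with $d(o,go)\ge cN$ has at least $c'N$ $\Lambda$-quick cuts.
\end{lemma}
\begin{proof}
Put $\ell=d(o,go)$ and $\psi=\psi_g$, and fix a geodesic $1=v_0,\dots,v_{|g|}=g$. For $r\in\Z$ let $\theta(r)$ be the least $i$ with $\psi(v_i)\ge r$, and put $\theta(r)=|g|$ if $r>\ell$. Then $\theta$ is non-decreasing with values in $[0,N]$. Let $\Lambda_0=8/c$. By the Hardy--Littlewood maximal inequality on $\Z$, all but at most $2N/\Lambda_0$ integers $r$ satisfy
\begin{equation}\label{max}
|\theta(r')-\theta(r)|\le\Lambda_0|r'-r|\qquad\text{for all }r'\in\Z .
\end{equation}
Let $r_0=\lceil K+2\delta'\rceil$. For large $N$, at least $cN/2$ integers in $[0,\ell-r_0]$ satisfy \eqref{max}. Take one of them, $r$, and put $a=v_{\theta(r)}$. Since $r\le\psi(a)\le r+K$, each $a$ arises from at most $K+1$ values of $r$. It remains to show that $(a,a^{-1}g)$ is a quick cut.

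A geodesic from $ao$ to $v_{\theta(r+r_0)}o$ has length at most $K\Lambda_0r_0$, and by (T) it passes within $\delta'$ of $z_{r+K+\delta'}$. Hence $d(ao,z_r)\le E':=K\Lambda_0r_0+K+2\delta'$. A Gromov product is $1$-Lipschitz in its base point, so for every $v\in G$,
\begin{align*}
(vo\cdot go)_{ao}&\ge\psi(v)-d(o,ao)\ge\psi(v)-r-E',\\
(vo\cdot o)_{ao}&\ge\ell-\psi(v)-d(go,ao)\ge r-E'-\psi(v).
\end{align*}
Given $t\ge1$, put $t'=\lceil t+E'+K\rceil$. The vertex $v=v_{\theta(r+t')}$ either equals $g$ or has $(vo\cdot go)_{ao}\ge t$. The vertex $v=v_{\theta(r-t')}$ either equals $1$ or has $(vo\cdot o)_{ao}\ge t$. By \eqref{max} both are within $\Lambda_0t'$ steps of $a$. So $\Lambda=\Lambda_0(E'+K+2)$ works.
\end{proof}

For $N\ge1$ let $\beta_N$ be the measure on $B_N$ given by $\beta_N(g):=e^{-\omega|g|}/N$. By Proposition \ref{kraft}, $\|\beta_N\|\le C_1$ for some $C_1$ independent of $N$.

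The following proposition is the heart of the proof. Its content is that $C$ does not depend on $h$. As in \cite{DY1}, we insert words into geodesics and bound the multiplicity of the resulting map.

\begin{prop}\label{dom}
For every $\varepsilon>0$ there is $C$ with the following property. For every $h\in G$ and all $N\ge N_0(\varepsilon,h)$ there is a measure $\sigma$ with $\|\sigma\|\le\varepsilon$ and
$$\beta_N\le\sigma+C\,\beta_{3N}*h*\beta_{3N}.$$
\end{prop}
\begin{proof}
Let $c=\varepsilon/4C_0$. By Proposition \ref{kraft}, the set $\{g:d(o,go)<cN\}$ has $\beta_N$-measure at most $\varepsilon/2$ for large $N$. Take $\Lambda,c'$ from Lemma \ref{cuts}. Take $t_0,D$ from Lemma \ref{meet} applied with $2\Lambda$. None of these constants depends on $h$. Define
$$W(g):=\sum_{x,y\in B_{3N},\ xhy=g}e^{-\omega(|x|+|y|-|g|)} .$$
If $W(g)>\eta N$, then $\beta_N(g)\le9\eta^{-1}(\beta_{3N}*h*\beta_{3N})(g)$. So it is enough to find $\eta>0$, independent of $h$, such that
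$$A:=\{g\in B_N: d(o,go)\ge cN,\ W(g)\le\eta N\}$$
satisfies $\beta_N(A)\le\varepsilon/2$ for large $N$.

For each $\Lambda$-quick cut $(a,b)$ of each element of $A$, choose $f_1,f_2\in\F$ such that $af_1hf_2b$ is reduced. Fix $f_1,f_2$ and $\tilde g\in G$, and put $\tilde h=f_1hf_2$. Let $\mathcal C$ be the set of cuts for which $f_1,f_2$ were chosen and $a\tilde hb=\tilde g$. We claim that for large $N$,
\begin{equation}\label{mult}
\sum_{(a',b')\in\mathcal C}e^{-\omega(|a'|+|b'|-|\tilde g|)}\le e^{2\omega(D+L)}\eta N+C_h ,
\end{equation}
where $C_h$ depends only on $h$ and $\varepsilon$.

Write $\psi=\psi_{\tilde g}$. Assuming $\mathcal C\ne\emptyset$, choose $(a,b)\in\mathcal C$ with $\psi(a)$ minimal, and put $g=ab\in A$. For $(a',b')\in\mathcal C$ let $t=\psi(a')-\psi(a\tilde h)$. Put $t_1=1+4(E+\delta)+2t_0$. We divide the cuts into two classes.

\smallskip\noindent{\bf First case: $t\le t_1$.} Here $a'$ is an $f_1$-marker of $\tilde g$, and
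$$\psi(a)\le d(o,a'o)\le\psi(a)+d(o,\tilde ho)+t_1+E .$$
By Lemma \ref{markers} the number of these cuts is bounded in terms of $h$ and $\varepsilon$. Each contributes at most $e^{\omega|\tilde h|}$ to \eqref{mult}. This gives the term $C_h$.

\smallskip\noindent{\bf Second case: $t>t_1$.} We first note that if $(o\cdot\tilde go)_z\le E$, then for $p\in X$,
\begin{equation}\label{prog}
\begin{aligned}
(p\cdot o)_z\ge t\ &\Longrightarrow\ \psi(p)\le\psi(z)-t+E+\delta,\\
(p\cdot\tilde go)_z\ge t\ &\Longrightarrow\ \psi(p)\ge\psi(z)+t-E-\delta .
\end{aligned}
\end{equation}
Indeed, under the first assumption
$$\min\{\psi(p),\psi(z)\}-\delta\le(p\cdot z)_o\le d(o,z)-t\le\psi(z)+E-t,$$
and $t>E+\delta$. The second line follows by exchanging $o$ and $\tilde go$.

By Lemma \ref{reduced}, \eqref{prog} applies to $z=a\tilde ho$ and to $z=a'o$. Since $\psi$ is $1$-Lipschitz, $t\le d(o,bo)$ and $t\le d(o,a'o)$. Now $b$ and $a'^{-1}$ are $\Lambda$-quick. So the path $(a\tilde hb_j)_j$, and a geodesic of the Cayley graph from $a'$ to $1$, both have initial segments of length at most $\Lambda t$ which cross
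$$[\psi(a\tilde h)+E+\delta,\ \psi(a')-E-\delta].$$
This interval has length at least $t/2\ge t_0$. By Lemma \ref{meet}, some $v=a\tilde hb_j$ is within $D$ of a geodesic from $a'$ to $1$. Hence
$$|v|+|v^{-1}a'|\le|a'|+2D .$$
Put $x=ab_jv^{-1}a'=a\tilde h^{-1}a^{-1}a'$. Then $x\tilde hb'=g$, and
$$|x|\le|a|+j+|v^{-1}a'|,\qquad|\tilde g|\le|v|+|b|-j .$$
Adding these inequalities gives $|x|+|\tilde g|\le|g|+|a'|+2D$. Therefore
$$|xf_1|+|f_2b'|-|g|\le|a'|+|b'|-|\tilde g|+2D+2L .$$
Moreover $(xf_1)h(f_2b')=g$, and $xf_1,f_2b'\in B_{3N}$ for large $N$. Different cuts in $\mathcal C$ have different $b'$, so they give different terms of $W(g)$. The second class thus contributes at most $e^{2\omega(D+L)}W(g)\le e^{2\omega(D+L)}\eta N$. This proves \eqref{mult}.

\smallskip
For large $N$ all the elements $\tilde g$ which occur lie in $B_{2N}$. Multiply \eqref{mult} by $e^{-\omega|\tilde g|}$, and sum over $\tilde g$ and the nine pairs $(f_1,f_2)$. By Lemma \ref{cuts},
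$$c'N^2\beta_N(A)\le9\big(e^{2\omega(D+L)}\eta N+C_h\big)\cdot2C_1N .$$
Choose $\eta$ so that $18C_1e^{2\omega(D+L)}\eta\le c'\varepsilon/4$. Then $\beta_N(A)\le\varepsilon/2$ for large $N$.
\end{proof}

\begin{thm}\label{transfer}
Let $\chi$ be a uniformly small function on a finitely generated group $G$.
\begin{itemize}
\item[1.] For every admissible generating set, $\mathbb E\chi(w_k)$ decays exponentially in $k$.
\item[2.] If $G$ is acylindrically hyperbolic, then for every finite symmetric generating set, $|B_k|^{-1}\sum_{g\in B_k}\chi(g)$ decays exponentially in $k$.
\end{itemize}
\end{thm}
\begin{proof}
Let $\nu,c,\lambda$ be as in \eqref{unif}. Suppose that finite measures satisfy $\mu\le\sigma+\xi*\nu^{*r}*\xi'$. Expanding the convolution power and using \eqref{unif}, we get for every finite measure $\zeta$
\begin{equation}\label{expand}
\int\chi\,d(\mu^{*m}*\zeta)\le c\big(\|\sigma\|+\|\xi\|\|\xi'\|\lambda^r\big)^m\|\zeta\| .
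\end{equation}

For Part 1, admissibility gives $k_0$ such that the law of $w_{k_0}$ is positive on the support of $\nu$. This law equals $\sigma+\theta\nu$ with $\theta>0$ and $\|\sigma\|=1-\theta$, and \eqref{expand} applies.

For Part 2, take $C$ from Proposition \ref{dom} with $\varepsilon=1/4$. Next choose $r$ with $CC_1^2\lambda^r\le1/4$. Finally choose $N$ large enough for all $h$ in the finite support of $\nu^{*r}$. Averaging Proposition \ref{dom} over $h$ gives
$$\beta_N\le\sigma+C\,\beta_{3N}*\nu^{*r}*\beta_{3N},\qquad\|\sigma\|\le1/4 .$$
Let $k\ge1$ and $m=\lfloor k/N\rfloor$. For each $(j_1,\dots,j_m)\in\{1,\dots,N\}^m$, a geodesic word for $g\in S_k$ splits into pieces of lengths $j_1,\dots,j_m$ and a remainder in $B_k$. Summing over these $N^m$ splittings gives $(\beta_N^{*m}*k\beta_k)(g)\ge e^{-\omega k}$. By \eqref{expand},
$$\sum_{g\in S_k}\chi(g)\le cC_1k\,2^{-\lfloor k/N\rfloor}e^{\omega k}.$$
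Summing over the radii completes the proof, since $\omega>0$ and $|B_k|\ge e^{\omega k}$.
\end{proof}

\section{Uniformly small sets}

For an action on a hyperbolic space let $\tau(g):=\lim_k d(o,g^ko)/k$, so that $g$ is loxodromic if and only if $\tau(g)>0$. Estimates which allow arbitrary elements between the random steps are a feature of Gou\"ezel's pivoting method \cite{Go}. We give a direct proof of the one we need.

\begin{prop}\label{lox}
For every non-elementary action of a group $G$ on a geodesic hyperbolic space, the function $e^{-\tau}$ is uniformly small. In particular, so is the set of non-loxodromic elements.
\end{prop}
\begin{proof}
Take $\F$ as at the beginning of Section 2, with $q=2^{20}$, and let $\nu$ be uniform on $\F$. Let $m\ge6$, fix $g_0,\dots,g_m$, and let $s_1,\dots,s_m\in\F$. As $\tau$ is conjugation invariant, we regard $w=g_0s_1g_1\cdots s_mg_m$ as a cyclic word.

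Initially all the letters $s_i$ are \emph{live}. For a live letter $s_i$, let $s_{i'}$ be the next live letter, and let $y_i$ be the product of everything strictly between them. We allow two moves:
\begin{itemize}
\item[(a)] If $\langle s_i^{-1},y_i\rangle>\kappa$, declare $s_i$ dead.
\item[(b)] If $\langle(s_iy_i)^{-1},s_{i'}\rangle>\kappa$, declare $s_i$ and $s_{i'}$ dead.
\end{itemize}
Dead letters remain in the product. Make moves until none is available or at least $m/2$ letters are dead. At least one letter survives.

Suppose that fewer than $m/2$ letters die. The product of the $s_iy_i$ over the live letters is conjugate to $w$, and all its powers are reduced words. By Lemma \ref{reduced}, $\tau(w)\ge m/2$.

We now count the tuples $(s_1,\dots,s_m)$ for which at least $m/2$ letters die. Cut the cycle at a surviving letter, which has at most $m$ possible positions. To each move attach the maximal interval of dead letters which, just after the move, contains the letters killed by it. We get between $m/4$ and $m$ distinct intervals, any two of which are nested or disjoint. By matching brackets, such a family is determined by its multisets of left and of right endpoints. So there are at most $\binom{2m}{m}^2\le16^m$ families.

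The family determines the letters killed by each move: they are the letters of its interval which lie in no smaller interval. By (S), the last of these one or two letters is determined by the other letters of the interval. Going through the intervals by increasing size, we see that at least $m/4$ letters are determined by the remaining ones. So these tuples have probability at most $m16^mq^{-m/4}=m2^{-m}$. Altogether $\mathbb Ee^{-\tau(w)}\le m2^{-m}+e^{-m/2}$.
\end{proof}

We record three consequences of Theorem \ref{transfer}. For hyperbolic groups, compare Part 1 with \cite{GTT} and Part 2 with \cite{CDS}. For WPD actions Part 1 is in \cite{DY1}. Part 3 is the large sieve of \cite{LM1}, now for balls.

\begin{cor}\label{three}
Let $G$ be a finitely generated acylindrically hyperbolic group. The following sets are exponentially small in the balls of every finite symmetric generating set.
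\begin{itemize}
\item[1.] The non-loxodromic elements of any non-elementary action of $G$ on a geodesic hyperbolic space.
\item[2.] Any subgroup $H$ such that $\ell^2(G/H)$ has no almost invariant vectors.
\item[3.] Any set $Z$ for which there are $c,d>0$ and normal subgroups $G_i$, $i\ge2$, such that: $[G:G_i]\le i^d$; $G_iG_j=G$ for $i\ne j$; $G$ has property $(\tau)$ with respect to the subgroups $G_i\cap G_j$; and the image of $Z$ in each $G/G_i$ has density at most $1-c$.
\end{itemize}
\end{cor}
\begin{proof}
We check that these sets are uniformly small. Part 1 is Proposition \ref{lox}. For the other two, let $\nu$ be the step of a lazy simple random walk. In Part 2, $\nu$ has norm $\lambda<1$ on $\ell^2(G/H)$ and the $g_i$ act unitarily, which gives \eqref{unif}.

In Part 3, there is $0<\lambda<1$ bounding the norm of $\nu$ on the functions of mean zero on every $G/(G_i\cap G_j)$. Let $w$ have law $g_0*\nu*\cdots*\nu*g_m$ with $m$ large, and put $I=\lfloor\lambda^{-m/2d}\rfloor$. For $i,j\le I$, the law of $w$ modulo $G_i\cap G_j$ differs from the uniform one, on any event, by at most $\lambda^mI^d\le\eta:=\lambda^{m/2}$. So the events $\{w\notin ZG_i\}$, $2\le i\le I$, have probabilities at least $c-\eta$ and pairwise covariances at most $3\eta$. By Chebyshev's inequality,
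$$\mathbb P(w\in Z)\le\big((I-1)^{-1}+3\eta\big)(c-\eta)^{-2}.\qedhere$$
\end{proof}

\section{Genevois--Horbez Theorem}

Fix a basis $x_1,\dots,x_n$ of $F_n$. Let $cv_n$ be the space of free minimal isometric actions of $F_n$ on simplicial metric trees. For a tree $T$ let $\ell_T$ denote translation length, and put
$$\Delta(T):=\min_{p\in T}\max_id(p,x_ip).$$
For $\varphi\in\aut(F_n)$ let $T\varphi$ be $T$ with the action precomposed by $\varphi$. For $b\in F_n$ let $\ad_b$ be conjugation by $b$.

The Cayley tree $T_0$ has a $\Delta(T')$-Lipschitz equivariant map to every $T'\in cv_n$. So the bounded cancellation lemma \cite[Lemma 3.1]{BFH} gives:
\begin{itemize}
\item[(B)] For every $T\in cv_n$ there is $C_T$, with $C_{T_0}=n$, such that for every $T'\in cv_n$ some equivariant map $f:T\to T'$ sends each segment $[x,y]$ into the $C_T\Delta(T')$-neighborhood of $[f(x),f(y)]$.
\end{itemize}
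In particular, $f$ sends the axis of each non-trivial element into the $C_T\Delta(T')$-neighborhood of its axis in $T'$.

The following is the case of free actions of $F_n$ in \cite[Proposition 3.2]{GH}.

\begin{thm}[Genevois--Horbez]\label{GH}
Let $\Gamma\le\aut(F_n)$ be a subgroup which is not virtually cyclic. Let $1\ne b\in F_n$ with $\ad_b\in\Gamma$, and let $T\in cv_n$ have edges of length one. Assume that:
\begin{itemize}
\item[1.] $\langle\ad_b\rangle$ has finite index in $\{\varphi\in\Gamma:\varphi(b)=b\}$.
\item[2.] The action of $\inn(F_n)\cong F_n$ on $T$ extends to the group generated by $\inn(F_n)$ and $\{\varphi\in\Gamma:\varphi(b)=b^{\pm1}\}$.
\item[3.] For every $b'$ in the $\Gamma$-orbit of $b$ and every $C\ge1$ there is $C'$ such that the following holds for all $\varphi\in\aut(F_n)$ and $\mathcal X\subseteq F_n\setminus\{1\}$. If the axes of the elements of $\mathcal X\cup\{b'\}$ share a segment of length $C'\ell_T(b')$, then the axes of their images under $\varphi$ share a segment of length $C\ell_T(\varphi(b'))$.
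\end{itemize}
Then $\Gamma$ is acylindrically hyperbolic.
\end{thm}

Genevois and Horbez apply their criterion to sufficiently filling elements $b$. We need the following form of that application.

\begin{prop}\label{filling}
Assume that $\ell_T(b)\ge\Delta(T)$ for all $T\in cv_n$. Then every subgroup of $\aut(F_n)$ which contains $\ad_b$ is virtually cyclic or acylindrically hyperbolic.
\end{prop}
\begin{proof}
If $\varphi(b)=b^{\pm1}$, then $\Delta(T_0\varphi)\le\ell_{T_0}(b)$. So these $\varphi$ have a finite image in $\out(F_n)$. Condition 1 follows, since the centralizer of $b$ is cyclic. The realization theorem for finite subgroups of $\out(F_n)$ \cite{Cu} provides $T$ satisfying Condition 2.

Let $b'=\alpha(b)$ with $\alpha\in\aut(F_n)$. There is $c_\alpha>0$ such that $\ell_{T'}(b')\ge\Delta(T'\alpha)\ge c_\alpha\Delta(T')$ for all $T'\in cv_n$. Apply (B) with $T'=T\varphi$, and put $B=C_T\Delta(T')$. Suppose that the axes in $T$ share a segment $[x,b'^mx]$. Then $f(x)$ and $b'^mf(x)$ are within $B$ of each of the corresponding axes in $T'$. These axes therefore share a segment of length at least
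$$m\ell_{T'}(b')-2B\ge(m-2C_T/c_\alpha)\,\ell_{T'}(b').$$
This is Condition 3.
\end{proof}

\section{Iwip and hyperbolic elements}\label{sec iwip}

An automorphism of $F_n$ is \emph{iwip} (or fully irreducible) if no positive power of it preserves the conjugacy class of a non-trivial proper free factor. It is \emph{hyperbolic} (or atoroidal) if no positive power of it fixes a non-trivial conjugacy class. Both properties depend only on the image in $\out(F_n)$. Throughout, $n\ge3$.

\begin{thm}[Mann, Mann--Reynolds; see \cite{Ma} and {\cite[Theorem 9.1]{DT}}]\label{mann}
The group $\out(F_n)$ acts on a hyperbolic graph $\mathcal I$, the intersection graph, whose loxodromic elements are exactly the hyperbolic iwip elements. All these elements are WPD.
\end{thm}

We use two standard facts about a group which is not virtually cyclic and acts on a hyperbolic space with a WPD loxodromic element. The action is non-elementary \cite[Proposition 6]{BF}, and the group is acylindrically hyperbolic \cite[Theorem 1.2]{Os}.

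We also use the projectivized closure $\overline{CV}_n$ of $cv_n$, which is compact \cite{CM}. An iwip element has two fixed points $T_\pm$ in it, and every other forward orbit converges to $T_+$ \cite{LL}. If the element is also hyperbolic, then $F_n$ acts freely on $T_\pm$ \cite{GJLL,LL}.

\begin{prop}\label{AH}
A subgroup $\Gamma\le\aut(F_n)$ which contains a hyperbolic iwip element is virtually cyclic or acylindrically hyperbolic.
\end{prop}
\begin{proof}
Let $\varphi\in\Gamma$ be hyperbolic and iwip, and put $H=\{u\in F_n:\ad_u\in\Gamma\}$. If $H$ is trivial, then $\Gamma$ embeds in $\out(F_n)$ and Theorem \ref{mann} applies. Assume $H\ne1$. We will find $b\in H$ as in Proposition \ref{filling}.

We have $\varphi(H)=H$. So the set of $T\in\overline{CV}_n$ with $\ell_T=0$ on $H$ is closed and $\varphi$-invariant. It contains neither $T_+$ nor $T_-$, so it is empty. By compactness there are non-trivial $u_1,\dots,u_r\in H$ such that $\max_i\ell_T(u_i)>0$ on all of $\overline{CV}_n$. We may assume that no two of them commute, since commuting elements have proportional translation lengths.

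Let $m(T)$ be the maximum of $\ell_T$ on the words of length at most two. The characteristic sets of the $x_i$ are at pairwise distance at most $m(T)/2$, so Helly's theorem for trees gives $\Delta(T)\le2m(T)$. The function $\max_i\ell_T(u_i)/m(T)$ is continuous and positive on $\overline{CV}_n$. Hence there is $c>0$ with
$$\max_i\ell_T(u_i)\ge c\Delta(T)\qquad\text{for all }T\in cv_n .$$

Fix an integer $P\ge(3n+1)/c$ and let $b=u_1^Q\cdots u_r^Q\in H$. The cancellation between cyclically adjacent factors is bounded independently of $Q$. So for large $Q$, the cyclic reduction of $b$ contains, as a cyclic word, the $P$-th power of the cyclic reduction of every $u_i$. Thus for each $i$ there are a conjugate $u$ of $u_i$ and a point $x$ on the axis of $b$ in $T_0$ with $u^Px\in[x,bx]$.

Let $T\in cv_n$, take $f:T_0\to T$ from (B), and put $B=n\Delta(T)$. Then
$$P\ell_T(u_i)\le d(f(x),u^Pf(x))\le d(f(x),bf(x))+B\le\ell_T(b)+3B .$$
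Taking the maximum over $i$ gives $\ell_T(b)\ge\Delta(T)$.
\end{proof}

We are ready for the main theorem. In it, $\tau$ is the translation length on $\mathcal I$.

\begin{thm}\label{main}
Let $n\ge3$ and let $\Gamma$ be a finitely generated subgroup of $\aut(F_n)$. Let $Z$ be the set of elements of $\Gamma$ which are non-iwip or non-hyperbolic. The following are equivalent:
\begin{itemize}
\item[1.] $\Gamma$ contains a hyperbolic iwip element, and its image in $\out(F_n)$ is not virtually cyclic.
\item[2.] $Z$ is exponentially small for the walk, for some (equivalently, every) admissible generating set of $\Gamma$.
\item[3.] $Z$ is exponentially small in balls, for some (equivalently, every) finite symmetric generating set of $\Gamma$.
\end{itemize}
When they hold, every finite symmetric generating set has constants $c,\alpha>0$ such that
$$|\{g\in B_k:\tau(g)\le\alpha k\}|\le ce^{-\alpha k}|B_k|\qquad\text{for all }k .$$
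The conditions hold for $\Gamma=\mathcal T_n$ and for every finitely generated $\Gamma$ containing it, in particular for $\aut(F_n)$.
\end{thm}
\begin{proof}
Assume Condition 1. By Theorem \ref{mann}, $\Gamma$ acts non-elementarily on $\mathcal I$, and $Z=\{\tau=0\}$. By Proposition \ref{lox}, $e^{-\tau}$ is uniformly small on $\Gamma$. By Proposition \ref{AH}, $\Gamma$ is acylindrically hyperbolic. Theorem \ref{transfer} now gives Conditions 2 and 3 for every generating set. Markov's inequality for $e^{-\tau}$ gives the displayed estimate.

Assume that Condition 1 fails, and fix a generating set. If $\Gamma$ has no hyperbolic iwip element, then $Z=\Gamma$. Otherwise the quotient of $\Gamma$ by $\Gamma_0:=\Gamma\cap\inn(F_n)$ is virtually cyclic, so $B_k$ meets $O(k)$ cosets of $\Gamma_0$. Note that $\Gamma_0\subseteq Z$. By the Cauchy--Schwarz inequality $\mathbb P(w_{2k}\in\Gamma_0)\ge c/k$ for some $c>0$, so Condition 2 fails.

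If $\Gamma$ itself is virtually cyclic, then Condition 3 fails because $1\in Z$ and $|B_k|=O(k)$. If it is not, then $\Gamma$ is acylindrically hyperbolic by Proposition \ref{AH}, and $\Gamma_0$ is an infinite normal subgroup. So $\Gamma_0$ acts non-elementarily in the acylindrical action of $\Gamma$ \cite[Section 7]{Os}, and in Section 2 we may take $\F\subseteq\Gamma_0$.

Some coset of $\Gamma_0$ contains a set $Y\subseteq S_k$ with $|Y|\ge c\,e^{\omega k}/k$, where $c>0$ is independent of $k$. For $a,a'\in Y$ choose $f\in\F$ such that $afa'^{-1}$ is reduced. This element lies in $\Gamma_0\cap B_{2k+L}$. By Lemmas \ref{reduced} and \ref{markers}, each element arises from $O(k)$ pairs $(a,a')$. By Theorem \ref{growth}, there is therefore $c'>0$ with
$$|Z\cap B_{2k+L}|\ge c'k^{-3}|B_{2k+L}|\qquad\text{for all }k\ge1 .$$
So Condition 3 fails.

Finally, $\mathcal T_n$ satisfies Condition 2 by the main theorem of \cite{LM3}. Hence it satisfies Condition 1, and so does every group containing it.
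\end{proof}

\end{document}
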